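# Sharp criteria for local hypoellipticity of the $\bar\partial$-Neumann problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give necessary and sufficient conditions for local hypoellipticity of the $\bar\partial$-Neumann problem on convex domains in $\mathbb C^2$, on convex domains in $\mathbb C^n$ in degree $n-1$, and on rotationally symmetric rigid domains in $\mathbb C^2$ that degenerate along a transverse curve. Sufficiency comes from a general criterion, valid in all degrees, which contains the theorem of Khanh and Zampieri. It also applies when no cut-off function has a gradient that is a superlogarithmic multiplier.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be smooth, bounded and pseudoconvex, with defining function $r$. Let $1\le q\le n-1$ and $N_q=\Box_q^{-1}$. We call $\Box_q$ *hypoelliptic at* $p\in b\Omega$ if $N_qf$ is smooth up to the boundary near $p$ whenever $f\in L^2_{(0,q)}$ is.

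### Previous results

Superlogarithmic estimates imply hypoellipticity (Kohn [K2]; see also Christ [Ch1]). Following Kohn's work on $\Box_b$ [K1], Khanh and Zampieri [KZ] (see also [BKZ]) proved hypoellipticity at $0$ under three hypotheses:

- (i) local compactness estimates hold;
- (ii) subelliptic estimates hold where $z'=(z_1,\dots,z_{n-1})\ne0$;
- (iii) $r_{z_1},\dots,r_{z_{n-1}}$ are subelliptic multipliers.

Baracco, Pinton and Zampieri [BPZ] showed that it suffices to have a system of cut-offs $\eta$ for which $\partial_b\eta$ and $\partial_b\bar\partial_b\eta^2$ are subelliptic multipliers. The strongest criteria I know, [BKPZ] for $\Box_b$ and [Fa] for $\Box$, use superlogarithmic multipliers instead.

For $\bar\partial_b$, Christ characterized hypoellipticity on three-dimensional tubes [Ch2]. He also showed that degeneracy along a transverse curve can destroy it [Ch3]. On convex domains compactness has a geometric characterization [FS], but I know of no earlier one for hypoellipticity.

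### New results

Put $d(z)=\operatorname{dist}(z,b\Omega)$ and
$$\Sigma_\delta=\{z\in\bar\Omega:d(z)<\delta\},\qquad L=\log(1/\delta),\qquad Q(u)=\|\bar\partial u\|^2+\|\bar\partial^*u\|^2 .$$
A function is *$q$-psh* if every sum of $q$ eigenvalues of its complex Hessian is nonnegative. We write $\bar\partial_b\chi$ for the component of $\bar\partial\chi$ orthogonal to $\bar\partial r$.

We use two local conditions. Each requires that every small $R>0$ admit a neighborhood $V$ of $p$ with the stated property.

**(B)** For every $M$, all $\delta<\delta(M)$ and every $a\in V\cap b\Omega$, there is a smooth negative $q$-psh function $b$ on $\Sigma_\delta\cap B(p,3R)$ with $b\le-1$ on $B(a,\delta^2)$ and $b\ge-\delta^M$ outside $B(p,R)$.

**(M)** For small $\delta$ there are smooth $\chi_\delta:\bar\Omega\to[0,1]$, equal to $0$ on $V$ and to $1$ outside $B(p,R)$, with $\|\chi_\delta\|_{C^2}\le\delta^{-1/2}$ and
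$$\int_{\Sigma_\delta}|\bar\partial_b\chi_\delta|^2|u|^2\le o(L^{-2})\,Q(u)$$
uniformly for $u\in\operatorname{Dom}Q$ of degree at least $q$.

Call a smooth bounded pseudoconvex domain *regular* if all its operators $N_k$ preserve $C^\infty(\bar\Omega)$.

**Theorem A.** *Suppose $\Omega$ coincides near $p$ with a regular domain. If (B) or (M) holds, then $\Box_q$ is hypoelliptic at $p$.*

Hypotheses (ii) and (iii) imply the hypotheses of Theorem A (§3.4).

A nondegenerate segment $I\subset b\Omega$ is called **$q$-flat** if there are $c>0$, numbers $\delta_k\to0$, segments $I_k\to I$, and complex affine $q$-planes $E_k\supset I_k$ such that
$$\{z\in E_k:\operatorname{dist}(z,I_k)\le c/\log(1/\delta_k)\}\subset\Sigma_{\delta_k}.$$

**Theorem B.** *Let $\Omega$ be convex near $p$.*

1. *If $p$ lies on no nondegenerate limit of $q$-flat segments, then $\Box_q$ is hypoelliptic at $p$.*
2. *If $p$ lies on an $(n-1)$-flat segment, then $\Box_{n-1}$ is not hypoelliptic at $p$.*

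*Hence, on an open subset of $b\Omega$ along which $\Omega$ is locally convex, $\Box_{n-1}$ is hypoelliptic if and only if no $(n-1)$-flat segment meets that subset.*

Flat segments in a convex boundary are complex tangential (§5.2, Step 1). So if the complex tangent hyperplane at $p$ meets $\bar\Omega$ locally only at $p$, hypoellipticity holds at $p$ in all degrees. None of (i)–(iii) is needed.

The next theorem gives the exact replacement for (iii) for radial models, convex or not.

**Theorem C.** *Near $0\in\mathbb C^2$ let $\Omega=\{\operatorname{Im}w>F(|z|)\}$, where $F(|z|)$ is smooth, $F(0)=0$, and $\Delta F>0$ for $z\neq0$. Put $\nu(s)=sF'(s)$ and, for a fixed small $s_0$,*
$$\omega(\delta)=\sup\{F(s_2)-F(s_1):0\le s_1\le s_2\le s_0,\ \nu(s_2)-\nu(s_1)\le\delta\}.$$
*Then $\Box_1$ is hypoelliptic at $0$ if and only if $\omega(\delta)\log(1/\delta)\to0$.*

Section 7 gives a domain covered by Theorem B to which none of the earlier criteria above applies. I do not prove necessity in Theorem B for $q<n-1$. Nor do I claim that Theorem A contains every case of [BPZ, Fa].

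The weighted estimates use ideas of Donnelly–Fefferman, Berndtsson–Charpentier [BC] and McNeal [Mc]. Testing against radial bumps goes back to Kerzman. The use of zeros of a Laplace transform in §6 follows Christ's approach to nonhypoellipticity.

## 2. Preliminaries

For a form $u$ put
$$H_\phi(u)={\sum_K}'\sum_{j,l}\phi_{j\bar l}u_{jK}\bar u_{lK},\qquad \partial\phi\lrcorner u={\sum_K}'\sum_j\phi_{z_j}u_{jK}\,d\bar z_K.$$
For a vector $\xi$, $H_\phi(\xi)$ is the complex Hessian. Let $P$ be the orthogonal projection onto $\ker\bar\partial$, and let $S=\bar\partial^*N$. The following facts are standard [St, Ch. 2].

We have $\bar\partial S=P$, $\bar\partial^*S^*=I-P$, $S=(I-P)SP$ and $N=S^*S+SS^*$. Since $\partial r\lrcorner u\in H^1_0$ for $u\in\operatorname{Dom}Q$, Hardy's inequality gives
$$\|u\|+\|d^{-1}\partial r\lrcorner u\|\lesssim Q(u)^{1/2}.\tag{2.1}$$
For smooth $\lambda\le0$,
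$$\int e^\lambda H_\lambda(u)\le Q(u).\tag{2.2}$$
If $\Psi\in C^\infty(\bar\Omega)$ is real and $h\perp\ker\bar\partial$, then $h=\bar\partial^*U$ for some $U$ with
$$\int e^\Psi H_\Psi(U)\le\int e^\Psi|h|^2.\tag{2.3}$$
Indeed, in $L^2(e^{-\Psi})$ write $e^\Psi h=\bar\partial^*_\Psi W$ with $\bar\partial W=0$. Apply the Morrey–Kohn–Hörmander inequality and put $U=e^{-\Psi}W$.

**Lemma 2.1.** *$\Omega$ coincides near $p$ with a regular domain if it is convex near $p$, or if its points of infinite type near $p$ lie on a smooth curve.*

*Proof.* In the first case, take a regularized maximum of a local convex defining function and $|z-p|^2-\epsilon^2$. It defines a smooth bounded convex domain, which is regular by [BS].

In the second case, there is a small smooth pseudoconvex $\Omega'\subset\Omega$ that coincides with $\Omega$ near $p$ and is strictly pseudoconvex along $b\Omega'\setminus b\Omega$ [Be]. Its boundary is a countable union of compact sets with property (P): pieces of the curve, finite type pieces of $b\Omega$ [Ca2], and strictly pseudoconvex pieces. So $b\Omega'$ has property (P) [Si], and $\Omega'$ is regular [Ca2]. ∎

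Fix a regularized maximum $m(x,y)$. It is smooth, convex and nondecreasing in each variable, with $m_x+m_y=1$ and $\max\le m\le\max+1$. It equals $\max(x,y)$ when $|x-y|\ge1$.

Let $\mathcal S$ be the class of smooth $\Phi$ for which $-e^{-\Phi}$ is $q$-psh. Equivalently, $H_\Phi(u)\ge|\partial\Phi\lrcorner u|^2$ in all degrees $\ge q$. The class $\mathcal S$ is closed under $m$ and under the truncation
$$\Phi^{A}=-\log(e^{-\Phi}+e^{-A}),\qquad \min(\Phi,A)-1\le\Phi^A\le\min(\Phi,A).$$

## 3. Proof of Theorem A

Let $u=N_qf$, and let $\zeta$ be a real cut-off with small support, equal to $1$ near $p$. Commuting $\zeta$ through the form $Q$ gives, on the regular domain,
$$\zeta u=N\big(\zeta f-\partial\zeta\lrcorner\bar\partial u+\bar\partial\zeta\wedge\bar\partial^*u\big)+S(\bar\partial\zeta\wedge u)-S^*(\partial\zeta\lrcorner u).$$
Here $N(\zeta f)$ is smooth, and all the other data are in $L^2$ and vanish near $p$.

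We may therefore assume that $\Omega$ is regular. Put $Y=\bar\Omega\setminus B(p,R)$. It suffices to prove:

$(*)$ *If $T\in\{N_q,S_q,S_{q+1}^*\}$ and $f\in L^2$ is supported in $Y$, then $T^*f$ is smooth near $p$.*

Take $r=-d$ near $b\Omega$, and shrink $V$ when necessary. For an integer $M\ge1$ write
$$\Sigma=\Sigma_{\delta^3},\qquad [u]=\|u\|_{L^2(\Omega\setminus\Sigma)},\qquad\Lambda=\delta^{-7M},\qquad\|u\|_\Psi^2=\int e^\Psi|u|^2 .$$
Constants in this section may depend on $M$, but not on $\delta$ or $a$.

### 3.1. Weights

**Lemma 3.1.** *For small $\delta$ and $a\in V\cap b\Omega$ there are smooth real functions $\Psi,\mu$ on $\bar\Omega$ with these properties.*

*(a) $\Psi\le C$ on $B(a,\delta^2)$, and $\Psi\ge ML-C$ on $Y\cap\Sigma$.*

*(b) $\mu\ge ce^\Psi$, and $\|\mu e^{-\Psi}u\|_\Psi\le2\|u\|_\Psi+\Lambda[u]$ for all $u$.*

*(c) Every $h\perp\ker\bar\partial$ of degree $\ge q-1$ equals $\bar\partial^*U$, where*
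$$\|U\|_\Psi\le Ch^\sharp,\qquad|(u,\partial\mu\lrcorner U)|\le\big(\tfrac c4\|u\|_\Psi+\Lambda[u]\big)h^\sharp\quad\text{for all }u.$$
*Under (B), $h^\sharp=\|h\|_\Psi$. Under (M), $U=S^*h$ and $h^\sharp=\|h\|_\Psi+\Lambda[S^*h]$.*

*Proof under (B).* We first extend the barrier to all of $\Sigma_\delta$. The function $\hat b=-\sqrt{-b}$ satisfies $H_{\hat b}(u)\ge|\partial\hat b\lrcorner u|^2/|\hat b|$. Take $\zeta\in C_c^\infty(B(p,3R))$ equal to $1$ on $B(p,2R)$. By Cauchy–Schwarz, $H_{\zeta^2\hat b}(u)\ge-C\delta^{M/2}|u|^2$. Thus
$$\zeta^2\hat b+C\delta^{M/2}(|z|^2-C')$$
is a barrier on $\Sigma_\delta$, with exponent $M/3$.

Let $s\in(0,1)$, to be chosen in terms of $M$. Take a barrier $b$ on $\Sigma_\delta$ with exponent $M/s$. Put $\Phi_0=-\log(-b)$ and $\Phi=m(\Phi_0^{ML/s},0)\in\mathcal S$. Then
$$0\le\Phi\le ML/s+1,\qquad\Phi\le1\text{ on }B(a,\delta^2),\qquad\Phi\ge ML/s-1\text{ on }Y\cap\Sigma_\delta .$$

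Let $\varphi=-\log(1-r/\delta^2)\le0$. Pseudoconvexity gives $H_r(\xi)\ge-C|r||\xi|^2-C|\xi||\partial r(\xi)|$. Hence
$$H_\varphi(\xi)=\frac{H_r(\xi)}{\delta^2-r}+\frac{|\partial r(\xi)|^2}{(\delta^2-r)^2}\ge-C|\xi|^2.$$

Put $\Psi_0=m(s\Phi+2M\varphi,-2)$. It equals $-2$ where $\delta/2\le d<\delta$, so it extends to $\bar\Omega$ by that constant. On $\Sigma$ it equals $s\Phi+2M\varphi$, and there $|\varphi|\le\delta$. Define
$$\Psi=\Psi_0+A|z|^2,\qquad\mu=e^{\Psi_0-2M\varphi}.$$
We can choose $A=A(M)$, independently of $s$, so that
$$H_\Psi(U)\ge|U|^2+s\,m_x|\partial\Phi\lrcorner U|^2 .$$

Property (a) is clear. We have $\Psi\le ML+C$ everywhere. Also $\mu e^{-\Psi}$ is at least $c:=\min e^{-A|z|^2}$, at most $2$ on $\Sigma$, and at most $C\delta^{-4M}$ everywhere. This gives (b).

Take $U$ from (2.3), so that $\|U\|_\Psi\le\|h\|_\Psi$. We have
$$\partial\mu=\mu\big(s\,m_x\partial\Phi-2Mm_y\partial\varphi\big),$$
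where $m_y=0$ on $\Sigma$ and $|\partial\varphi|\lesssim\delta^{-2}$. Therefore
$$|(u,\partial\mu\lrcorner U)|\le(2\sqrt s\,\|u\|_\Psi+\Lambda[u])\|h\|_\Psi.$$
Choose $s$ with $2\sqrt s\le c/4$.

*Proof under (M).* Write $\chi=\chi_\delta$ and $\bar\partial\chi=\bar\partial_b\chi+\gamma\bar\partial r$ near $b\Omega$. Take $\theta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
$$\psi=\tfrac12ML\big(\chi-\gamma r\theta(r/\delta)\big),\qquad\Psi=2\operatorname{Re}\psi,\qquad\mu=e^\Psi,\qquad c=1 .$$
Then $\Psi=ML\chi+o(1)$, so (a) and (b) hold. Moreover $|\nabla\psi|\le\delta^{-1}$, and on $\Sigma_\delta$
$$|\bar\partial\psi||v|+|\partial\psi\lrcorner v|\lesssim L\big(|\bar\partial_b\chi||v|+\delta^{1/2}|v|+\delta^{-1/2}|\partial r\lrcorner v|\big).$$
By (M) and (2.1),
$$\||\bar\partial\psi|v\|+\|\partial\psi\lrcorner v\|\le o(1)Q(v)^{1/2}+C\delta^{-1}[v].\tag{3.1}$$
Take $U=S^*h$ and $v=e^\psi U$. Then $\bar\partial v=\bar\partial\psi\wedge v$ and $\bar\partial^*v=e^\psi h-\partial\psi\lrcorner v$, while $\delta^{-1}[v]\le o(1)\Lambda[U]$. So (3.1) gives first $Q(v)^{1/2}\lesssim h^\sharp$, and then $\|\partial\Psi\lrcorner U\|_\Psi\le o(1)h^\sharp$. This proves (c). ∎

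### 3.2. Weighted bounds with interior errors

A *word* is a nonempty composition of the operators $P,S,S^*$. Put $E_l(g)=\Lambda\sum_W[Wg]$, summed over words of length at most $l$.

Since $(\mu u,\bar\partial^*U)=(\mu\bar\partial u,U)+(u,\partial\mu\lrcorner U)$, Lemma 3.1 gives
$$|(\mu u,h)|\le\big(\tfrac c4\|u\|_\Psi+C\|\bar\partial u\|_\Psi+C\Lambda[u]+C\Lambda[\bar\partial u]\big)h^\sharp.\tag{3.2}$$
We claim that
$$\|Tg\|_\Psi\lesssim\|g\|_\Psi+E_2(g)\qquad\text{for }T=P_{k-1},\,S_k,\,S_k^*,\quad k\ge q.$$

- For $P$, take $u=Pg$ and $h=g-u$, noting that $S^*h=S^*g$. In $c\|u\|_\Psi^2\le(\mu u,g)-(\mu u,h)$, use (b) and (3.2), and absorb. Under (B), the only error that arises is $\Lambda[Pg]$.
- For $S$, take $u=h=Sg$ in (3.2), and use the bound for $\bar\partial u=Pg$.
- For $S^*$, take $h=g-Pg$ and $U$ as in (c). Under (M), $S^*g=U$. Under (B), $S^*g=PU$, and we apply the bound for $P$, whose error is $\Lambda[PU]=\Lambda[S^*g]$.

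Since $N=S^*S+SS^*$, every $T$ in $(*)$ satisfies
$$\|Tg\|_\Psi\lesssim\|g\|_\Psi+E_3(g).\tag{3.3}$$

### 3.3. Proof of $(*)$

Let $\vartheta$ be the formal adjoint of $\bar\partial$. Applying $-\Delta/4=\bar\partial\vartheta+\vartheta\bar\partial$ to $Pg$, $Sg$ and $S^*g$ gives $\bar\partial\vartheta g$, $\vartheta g$ and $\bar\partial g$ respectively. Hence $\Delta^3Wg=0$ off $\operatorname{supp}g$ for every word of length at most $3$.

Choose a real radial $\kappa\in C_c^\infty(B(0,1))$ with $\int\kappa=1$ and $\int|x|^2\kappa=\int|x|^4\kappa=0$. Let $\kappa_x$ be its rescaling to $B(x,d(x)/2)$, with integral $1$. By Pizzetti's mean value formula, $\kappa_x$ reproduces the value at $x$ of solutions of $\Delta^3v=0$.

Fix an integer $j\ge1$ and put $k=7j+1$. On a regular domain all words preserve $C^\infty(\bar\Omega)$, and they are continuous on it by the closed graph theorem. So there is an integer $l\ge4$, depending only on $k$, such that
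$$\|W^*(\kappa_x\,d\bar z_I)\|_{C^k}\lesssim\delta^{-l}\qquad(x\notin\Sigma)$$
for words of length at most $3$.

Let $z\in\Omega$ have small depth $\epsilon=d(z)$ and nearest boundary point $a\in V$. Choose
$$\delta=\epsilon^{1/l},\qquad M=jl,\qquad g=\epsilon^k(\partial^\alpha\kappa_z)\,d\bar z_J,\quad|\alpha|=k,$$
where $\partial^\alpha$ is a real derivative. Then $\operatorname{supp}g\subset B(a,\delta^2)$ and $\|g\|\lesssim\epsilon^{-n}$.

For $x\notin\Sigma$, the ball $B(x,d(x)/2)$ misses $\operatorname{supp}g$. Integrating by parts $k$ times,
$$|(Wg)_I(x)|=|(g,W^*(\kappa_xd\bar z_I))|\lesssim\epsilon^k\delta^{-l}=\epsilon^{7j}=\Lambda^{-1}.$$
Thus $E_3(g)\lesssim1$. Use (3.3) and (a) on $Y\cap\Sigma$, and the last display on $Y\setminus\Sigma$. This gives $\|Tg\|_{L^2(Y)}\lesssim\epsilon^{j/2-n}$.

Finally, $(f,Tg)=\pm\epsilon^k\partial^\alpha(T^*f)_J(z)$. Hence
$$|\nabla^kT^*f(z)|\lesssim d(z)^{j/2-n-k}\|f\|.$$
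Integrating along normals and using interior regularity, we find that all derivatives of order less than $j/2-n$ are bounded. This holds on a neighborhood of $p$ independent of $j$. So $(*)$ and Theorem A follow. ∎

### 3.4. The Khanh–Zampieri theorem

Assume (ii) and (iii) for $(0,1)$-forms. These estimates pass to higher degrees by applying them to the forms $\sum_ju_{jK}d\bar z_j$. Subellipticity implies finite type [Ca1].

If some $r_{z_j}(0)\ne0$ with $j<n$, then (iii) gives a subelliptic estimate at $0$. Otherwise $b\Omega\cap\{z'=0\}$ is a smooth curve. In both cases Lemma 2.1 applies.

Take $\chi=1-\chi_1(z')\chi_2(z_n)$ with fixed cut-offs $\chi_1,\chi_2$. On the support of $\nabla\chi$,
$$|\bar\partial_b\chi|\lesssim|\nabla\chi_1|\chi_2+\sum_{j<n}|r_{z_j}|.$$
Use $\int_{\Sigma_\delta}|v|^2\lesssim\delta^{2\epsilon}\|v\|_{H^\epsilon}^2$, valid for $0<\epsilon<1/2$. Then (ii) and (iii) give (M), with $O(\delta^{2\epsilon})$ in place of $o(L^{-2})$.

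## 4. Sufficiency in Theorems B and C

By Lemma 2.1 and Theorem A, it suffices to verify (B). We will often use that a nonnegative smooth function $\phi$ satisfies $|\nabla\phi|\lesssim\phi^{1/2}$ on compact subsets.

**Lemma 4.1.** *Let $r$ be a psh defining function near $p$. Let $G$ be a smooth real vector-valued function with*
$$|\partial G(\xi)|^2\lesssim H_r(\xi),\qquad|H_G(\xi)|\lesssim H_r(\xi)^{1/2}|\xi|.\tag{4.1}$$
*Put $Z=\{z\in\Sigma_\delta\cap B(p,3R):|G(z)-G(a)|<2\delta^{1/4}\}$. Suppose that, with the quantifiers of (B), there is $\Phi_2\in\mathcal S$ on $Z$ with $\Phi_2\le C$ on $B(a,\delta^2)$ and $\Phi_2\ge ML$ on $Z\setminus B(p,R)$. Then (B) holds.*

*Proof.* Put $\rho=(1+|G-G(a)|^2/\delta)^{1/2}$ and $\lambda=e^{r/\delta}+|z|^2$. On $\Sigma_\delta$ we have
$$H_\lambda(\xi)\gtrsim\delta^{-1}H_r(\xi)+|\xi|^2+|\partial\lambda(\xi)|^2 .$$
The function $(1+|x|^2)^{1/2}$ is convex and has bounded gradient. So (4.1) gives $|\partial\rho(\xi)|^2\lesssim H_\lambda(\xi)$ and $H_\rho\ge-CH_\lambda$.

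Hence $\Phi_1=c_1(\rho+C_1\lambda)$ belongs to $\mathcal S$ for suitable constants. It is bounded on $B(a,\delta^2)$, and it is at least $c_1\delta^{-1/4}$ where $|G-G(a)|\ge\delta^{1/4}$.

Define $\Phi=m(\Phi_1,\Phi_2^{ML})$ on $Z$, and $\Phi=\Phi_1$ elsewhere. The two definitions agree where $|G-G(a)|>\delta^{1/4}$. Then $b=-e^{C'-\Phi}$ is a barrier with exponent $M-1$. ∎

### Proof of Theorem B(1)

Let $r$ be convex near $p$, and take $G=\nabla r$. Since $D^2r\ge0$, we have $|D^2r\,\xi|^2\lesssim D^2r(\xi,\xi)\le4H_r(\xi)$. This gives the first inequality of (4.1). The second follows from $H_G(\xi)=\nabla H_r(\xi)$ and $H_r\ge0$.

Put $\ell(z)=\nabla r(a)\cdot(a-z)$. Convexity gives, for $z\in\bar\Omega$ near $p$,
$$|r(z)|\le\ell(z)\le|r(z)|+C|G(z)-G(a)|.$$
So the convex body $K=\{z\in\bar\Omega\cap\bar B(p,3R):\ell(z)\le\delta^{1/5}\}$ satisfies $Z\subset K\subset\Sigma_{\delta^{1/6}}$.

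By John's theorem there are a point $z_c$ and a positive real quadratic form $e$ with
$$\{e(z-z_c)\le1\}\subset K\subset\{e(z-z_c)\le4n^2\}.$$
The function $\lambda=e(z-z_c)$ has complex Hessian $h(\xi)=\frac12(e(\xi)+e(i\xi))$, and $|\partial\lambda(\xi)|^2\le8n^2h(\xi)$ on $K$. Let $\mu_1\le\dots\le\mu_n$ be the eigenvalues of $h$. Put
$$|\xi|_*^2=h(\xi)+\mu_q|\xi|^2,\qquad\rho_2=(1+|z-a|_*^2)^{1/2}.$$
On $(0,q)$-forms $H_\lambda(u)\ge\mu_q|u|^2$, so $|\partial\rho_2\lrcorner u|^2\le(1+q)H_\lambda(u)$. Since $\rho_2$ is convex, $\Phi_2=c_n(\rho_2+\lambda)$ belongs to $\mathcal S$ on $K$.

The body $K$ contains a ball of radius $\gtrsim\delta^{1/5}$. Hence $\mu_n\lesssim\delta^{-2/5}$, and $\Phi_2\le C$ on $B(a,\delta^2)$.

By hypothesis and compactness, $p$ has a compact neighborhood $V\subset B(p,R/2)$ such that no segment $[a,z]$ with $a\in V$ and $R\le|z-p|\le3R$ is a limit of $q$-flat segments. It remains to show that $|z-a|_*/L\to\infty$, uniformly for $a\in V\cap b\Omega$ and $z\in K\setminus B(p,R)$.

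Suppose instead that $|z-a|_*\lesssim L$ along a sequence $\delta\to0$. We may assume that $a,z,z_c$ converge to $a^0,z^0,z_c^0$. For $v=(z-a)/|z-a|$ we have $h(v)+\mu_q\lesssim L^2$.

Let $E$ be spanned by $v$ and by $q-1$ orthonormal vectors that are orthogonal to $v$ and lie in the span of the first $q$ eigenvectors of $h$. On $E$ we have $e(\xi)\le2h(\xi)\lesssim L^2|\xi|^2$. So $z_c+D\subset K$ for a ball $D\subset E$ of radius $c/L$. By convexity,
$$(1-\theta)[a,z]+\theta z_c+\theta D\subset K\subset\Sigma_{\delta^{1/6}}\qquad(0<\theta<1).$$
Thus $(1-\theta)[a^0,z^0]+\theta z_c^0$ is $q$-flat. Letting $\theta\to0$ contradicts the choice of $V$. ∎

### Sufficiency in Theorem C

Take $r=F-\operatorname{Im}w$ and $G=\nu(|z|)=z\cdot\nabla F$. Then $|\nabla G|=|z|\Delta F$ and $\Delta G=2\Delta F+z\cdot\nabla\Delta F$, so (4.1) holds.

Write $a=(z_a,w_a)$. On $Z$,
$$|\operatorname{Im}(w-w_a)|\le\eta:=\omega(2\delta^{1/4})+\delta^{1/2}=o(1/L).$$
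Hence, for a small absolute constant $c$,
$$\Phi_2=c\Big[\big(1+\eta^{-2}|w-w_a|^2\big)^{1/2}+\eta^{-2}\big(\operatorname{Im}(w-w_a)\big)^2\Big]$$
belongs to $\mathcal S$ on $Z$ and is bounded on $B(a,\delta^2)$.

Take $V=B(0,R/4)$. Since $\nu$ is strictly increasing, $|z|\le R/3$ on $Z$ for small $\delta$. So $|w-w_a|\ge R/3$ on $Z\setminus B(0,R)$, and there $\Phi_2/L\to\infty$. Lemma 4.1 applies. ∎

## 5. Necessity in Theorem B

### 5.1. Forms of degree $n-1$

Use coordinates $(z,w)\in\mathbb C^{n-1}\times\mathbb C$ with $w=z_n=t+iy$, in which $r=f(z,t)-y$. Put $\varrho=-r$. In the coordinates $(z,t,\varrho)$, which preserve volume,
$$X_j:=\partial_{z_j}-\frac{r_{z_j}}{r_w}\partial_w\quad\text{becomes}\quad\partial_{z_j}-c_j\partial_t,\qquad c_j=\frac{f_{z_j}}{f_t+i},$$
and $\partial_{\bar w}$ becomes $\frac12(\partial_t+i\partial_\varrho-f_t\partial_\varrho)$.

Identify a vector $v=(v_1,\dots,v_n)$ with the contraction of $\sum v_j\partial_{\bar z_j}$ into $d\bar z_1\wedge\dots\wedge d\bar z_n$. Up to signs, $\vartheta v$ has components $D_{jl}v=\partial_{z_j}v_l-\partial_{z_l}v_j$ for $j<l$. The boundary condition says that $v$ is proportional to $(r_{z_j})$.

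For smooth $g$ supported in the chart, the form $U=-2ig\,(r_{z_1},\dots,r_{z_n})$ therefore lies in $\operatorname{Dom}Q$. For $j,l<n$,
$$U_n=(1-if_t)g,\quad D_{jn}U=(1-if_t)X_jg,\quad D_{jl}U=-2i(f_{z_l}X_jg-f_{z_j}X_lg).\tag{5.1}$$
Write $U-PU=\bar\partial^*\alpha$ with $\alpha$ of degree $n$. Then $\|U-PU\|^2=(\bar\partial U,\alpha)$, and (2.1) gives $\|\alpha/d\|\lesssim\|\bar\partial^*\alpha\|$. Hence
$$\|U-PU\|\lesssim\|\varrho\,(|g|+|\bar\partial g|)\|.\tag{5.2}$$

Suppose $\Box_{n-1}$ is hypoelliptic at $p$. Then each $R>0$ admits a neighborhood $V'$ of $p$ with
$$\|NG\|_{H^1(V'\cap\Omega)}\le C\|G\|\quad\text{whenever }G=0\text{ on }B(p,R/4).\tag{5.3}$$
This follows from Baire's theorem, applied to the closed convex symmetric sets $\{G:\|NG\|_{H^1(\Omega\cap B(p,1/j))}\le j\}$.

### 5.2. Proof of Theorem B(2)

Assume that $p$ lies on an $(n-1)$-flat segment and that (5.3) holds. We show that (5.3) forces the solution of a model Dirichlet problem to decay like a fixed power of the frequency. A positivity argument then rules this out.

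**Step 1: geometry.** Choose $p_k\in I_k$ tending to $p$. Write $\delta=\delta_k$ and $\rho=c/L$. Center unitary coordinates at the boundary point nearest $p_k$, so that $f\ge0$ is convex and $f(0)=0$. All constants below are uniform in $k$.

We have $y\ge0$ on the ball of radius $\rho$ about $p_k$ in $E_k$, and $y(p_k)\le\delta$. So $|dw|\le\delta/\rho$ on $E_k$. This argument works for every $q$, and shows that flat segments are complex tangential.

Put $F(z)=f(z,0)$ and $B=\Delta F$. Projecting to the $z$-space, we get $0\le F\lesssim\delta^{1/2}$ on the $\rho/2$-neighborhood of a segment of fixed length issuing from $0$. Let $\Gamma$ be the $\rho/4$-neighborhood of that segment. Taylor's formula at scale $\delta^{1/6}$, and $|f_t|\lesssim f^{1/2}$, give
$$|\nabla F|+B+|f_t(z,0)|\lesssim\delta^{1/6}\quad\text{on }\Gamma.\tag{5.4}$$
Convexity also gives, at $t=0$,
$$|\nabla^2F|\lesssim B,\qquad|\nabla_zf_t|+|\nabla B|\lesssim B^{1/2}.\tag{5.5}$$

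**Step 2: the model problem.** Let $Z_j=\partial_{z_j}-\tau F_{z_j}$ for $\tau>0$. Let $A$ be the divergence-free vector field with components $(F_{y_j},-F_{x_j})$. Then
$$4\sum Z_j^*Z_j=-(\nabla+i\tau A)^2+\tau B .$$
For small fixed $R$, let $u=u_\tau$ solve $\sum Z_j^*Z_ju=0$ in $\{|z|<R\}$ with boundary value $1$.

Let $\xi_s$ be Brownian motion in $\mathbb C^{n-1}$, and let $T$ be its exit time from this ball. Itô's formula gives the Feynman–Kac–Itô representation
$$u_\tau(z)=\mathbb E_ze^{-\tau W},\qquad W=\frac12\int_0^TB(\xi_s)\,ds-i\int_0^TA(\xi_s)\cdot d\xi_s .\tag{5.6}$$
Since $\operatorname{Re}W\ge0$, we have $|u|\le1$.

Fix a real $\eta\in C_c^\infty(\{|z|<R\})$ equal to $1$ for $|z|\le R/2$. Caccioppoli's inequality gives
$$\int_{\operatorname{supp}\eta}\big(|(\nabla+i\tau A)u|^2+\tau B|u|^2\big)\lesssim1.\tag{5.7}$$
Thus $Z_j(\eta u)$, $Z_j^*(\eta u)$ and $\sum Z_j^*Z_j(\eta u)$ are bounded in $L^2$. The last of these vanishes for $|z|<R/2$.

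Take $\theta\in C_c^\infty(-1,1)$ with $0\le\theta\le1$ and $\theta=1$ near $0$. Set
$$\kappa(z)=\theta\big(\tau^{9/10}(B^2+f_t(z,0)^2)+\tau^{13/10}|\nabla F|^2\big).$$

**Step 3: decay.** We claim that there is $R'>0$ such that, for large $k$ and all $\tau\ge1$,
$$\int_{|z|<R'}|\kappa u_\tau|^2\le C_R\,\tau^{-1/20}.\tag{5.8}$$
The exponent does not depend on $R$. We may assume that $\tau$ is large. Put
$$\sigma=\tau^{-11/20},\qquad e(z)=\tau^{-1/20}\big(1+(\tau B)^{1/2}\big),$$
$$E=(\tau/\sigma)^{1/2}\theta(t/\sigma)\theta(\varrho/\sigma)e^{i\tau(t+i\varrho)}.$$
Let $\Pi=\{z\in\operatorname{supp}\kappa,\ |z|\le R,\ |t|\le\sigma,\ 0\le\varrho\le\sigma\}$ and $\hat E=(\tau/\sigma)^{1/2}e^{-\tau\varrho}1_\Pi$.

By (5.5), $|\nabla_zf-\nabla F|\lesssim\sigma B^{1/2}+\sigma^2$ on $\Pi$. Consequently, on $\Pi$,
$$B+|f_t|\lesssim\tau^{-9/20},\qquad|\nabla_zf|\lesssim\tau^{-13/20},$$
$$|\nabla\kappa|\lesssim\tau^{9/20}B^{1/2}+\tau^{13/20}B\lesssim e,\qquad\tau|c_j+iF_{z_j}|+|c_j|/\sigma\lesssim e .$$
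For any smooth $a(z)$ it follows that
$$\begin{aligned}X_j(\kappa aE)&=\kappa(Z_ja)E+O(e|a|\hat E),\\ \bar X_j(\kappa aE)&=-\kappa(Z_j^*a)E+O(e|a|\hat E),\\ \partial_{\bar w}(\kappa aE)&=O(\tau^{11/20}|a|\hat E).\end{aligned}\tag{5.9}$$

Take $g=\kappa\eta uE$, let $U$ be as in §5.1, and put $h_j=\kappa Z_j(\eta u)E$. By (5.1), (5.2), (5.7) and (5.9), for $j,l<n$,
$$\|D_{jn}U-h_j\|+\|D_{jl}U\|+\|U-PU\|\lesssim\tau^{-1/20}.\tag{5.10}$$

Let $v\in\operatorname{Dom}Q$ be smooth. Put $v_j'=v_j-(r_{z_j}/r_w)v_n$, so that $|v_j'|\lesssim|\partial r\lrcorner v|$. Integrating by parts, the boundary terms cancel and
$$\sum_j(h_j,D_{jn}v)=-\sum_j(\bar X_jh_j,v_n)+\sum_j(\partial_{\bar w}h_j,v_j').\tag{5.11}$$
By (2.1) and (5.9), the last sum is $O(\tau^{-9/20})Q(v)^{1/2}$.

To handle the other sum, note that $H_r^{1/2}$ is a seminorm and $(\Delta_zf)^{1/2}$ is Lipschitz. So on $\Pi$,
$$B^{1/2}|v_n|\lesssim H_r(v)^{1/2}+\sigma|v|+|\partial r\lrcorner v|.$$
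Apply (2.2) with $\lambda=e^{\tau r}-1$ to a fixed cut-off of $v$, and use (2.1). We obtain
$$\|e(z)\,e^{-\tau\varrho/2}v_n\|_{L^2(\Pi)}\lesssim\tau^{-1/20}Q(v)^{1/2}.$$

Let $G=(0,\dots,0,\kappa E\sum Z_j^*Z_j(\eta u))$. Then $\|G\|\lesssim1$, and $G=0$ on $B(p,R/4)$ for large $k$. The last estimate and (5.9)–(5.11) give
$$Q(PU,v)=(\vartheta U,\vartheta v)=(G,v)+O(\tau^{-1/20})Q(v)^{1/2}.$$
By density we may take $v=PU-NG$. With (2.1) and (5.10), this yields $\|U-NG\|\lesssim\tau^{-1/20}$.

Choose $R'<R/2$ so small that $\Pi\cap\{|z|<R'\}\subset V'$ for large $k$ and $\tau$. We have $E=(i\tau)^{-1}\partial_tE+O(\tau^{-9/20}\hat E)$ on $\Pi$. Integrating by parts in $t$ and using (5.3),
$$\Big|\int_{|z|<R'}(NG)_n\,\bar g\Big|\lesssim\tau^{-9/20}.$$
On the other hand,
$$\operatorname{Re}\int_{|z|<R'}U_n\bar g=\int_{|z|<R'}|g|^2\gtrsim\int_{|z|<R'}|\kappa u|^2.$$
This proves (5.8).

**Step 4: positivity.** Start the Brownian motion at a point with $|z|<\rho/8$. Apply Harnack's inequality along a chain of $O(R/\rho)$ balls. The probability of reaching $|z|=R$ before leaving $\Gamma$ is then at least $e^{-CR/\rho}=\delta^{C_0R}$, with $C_0$ independent of $R$. Fix $R$ with $C_0R<1/1000$.

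Let $W'$ be defined like $W$, but stopped on leaving $\Gamma\cap\{|z|<R\}$. By (5.4) and Itô's isometry, $\mathbb E_z|W'|\lesssim\delta^{1/6}$. With $\beta=\delta^{1/12}$, Markov's inequality gives
$$\mathbb P_z(|W|\le\beta)\ge\delta^{C_0R}-C\beta\ge\tfrac12\delta^{C_0R}.$$

Let $s=1/50$. For $\operatorname{Re}\zeta>0$ we have $\operatorname{Re}\zeta^{-s}\ge\cos(\pi s/2)|\zeta|^{-s}$. So (5.6) gives
$$\operatorname{Re}\int_0^\infty e^{-\beta\tau}u_\tau(z)\tau^{s-1}d\tau=c_s\operatorname{Re}\mathbb E_z(\beta+W)^{-s}\gtrsim\delta^{C_0R-1/600},$$
where $c_s=\int_0^\infty e^{-x}x^{s-1}dx$.

The range $\tau>\beta^{-2}$ contributes $O(1)$. For $\tau\le\beta^{-2}$, (5.4) shows that $\kappa=1$ on $\Gamma$. Integrate over $|z|<\rho/8$ and use (5.8):
$$\rho^{2n-2}\delta^{C_0R-1/600}\lesssim1+\int_1^\infty\tau^{-1/40+1/50-1}d\tau\lesssim1.$$
Since $\rho=c/\log(1/\delta)$, the left side tends to infinity. This contradiction proves Theorem B(2). ∎

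## 6. Necessity in Theorem C

Suppose that, along a sequence $\delta\to0$, there are $s_1<s_2$ with
$$\nu(s_2)-\nu(s_1)\le\delta,\qquad F(s_2)-F(s_1)\ge c/L.$$
Since $\nu'=s\Delta F>0$ for $s>0$, we have $s_2\to0$.

Extend $F$ radially to $\mathbb C$ with $\Delta F>0$ off $0$. The function $\gamma(y)=\log F^{-1}(y)$ is concave on $(0,\infty)$, and $\gamma'(F)=1/\nu$.

**A zero of a Laplace transform.** Since $\nu$ is increasing and $\nu(x)\lesssim x^2$,
$$F(s)=\int_0^s\frac{\nu(x)}x\,dx\lesssim\nu(s)^{1/2}.$$
So on the upper half $J_0$ of $[F(s_1),F(s_2)]$ we have $\nu\gtrsim L^{-2}$, and $\gamma'$ oscillates there by $O(\delta L^4)$. Let $y_0$ be the midpoint of $J_0$ and put
$$\beta=\gamma'(y_0),\qquad\Theta(y)=\gamma(y_0)+\beta(y-y_0)-\gamma(y).$$
Then $\beta\to\infty$ and $\beta\lesssim L^2$. The function $\Theta$ is convex and nonnegative, and $\Theta\le\delta^{1/2}$ on $J_0$.

For $\delta^{1/2}\le\epsilon\le\delta^{1/4}$, the intervals $J(\epsilon)=\{\Theta\le\epsilon\}$ have length $\gtrsim1/L$. They shrink to $0$, because $\Theta'\to\infty$ at each fixed $y>0$.

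Divide this range of $\epsilon$ into $\lfloor\sqrt L\rfloor$ equal geometric steps. By the pigeonhole principle, one step $[\epsilon/K,\epsilon K]$ satisfies $|J(\epsilon K)|/|J(\epsilon/K)|\to1$, where $K\to\infty$. Put $J=J(\epsilon/K)$ and $k=\lceil1/\epsilon\rceil$. Let $x=2(y-y_c)/|J|$, where $y_c$ is the midpoint of $J$.

In the variable $x$, $e^{-2k\Theta}$ tends to the indicator function of $[-1,1]$. By convexity, $k\Theta\ge K|y-y_0|/|J(\epsilon K)|$ outside $J(\epsilon K)$. Hence
$$\int e^{-2k\Theta-\zeta x}dx\to\frac{2\sinh\zeta}\zeta$$
locally uniformly in $\zeta\in\mathbb C$. By Hurwitz's theorem the left side has zeros $\zeta_\delta\to i\pi$. Set
$$\lambda=\zeta_\delta/|J|,\qquad\tau=k\beta+\lambda,\qquad T=\operatorname{Re}\tau,\qquad\phi(y)=e^{-k\Theta(y)-\lambda(y-y_c)}.$$
Then $|\lambda|\lesssim L$, $T\ge\delta^{-1/4}$ and $\int_0^\infty\phi^2=0$. The function $|\phi|$ is log-concave and uniformly bounded, and it tends to $1$ on $J$.

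**An exact local solution.** Define
$$h=(z/|z|)^k\phi(F)e^{i\tau(t+i\varrho)},\qquad a(y)=\frac1{2\tau}+\phi(y)^{-2}\int_0^y\phi^2,\qquad g=a(F)\,h .$$
The function $h$ is a constant multiple of $z^ke^{i\tau w}$. Since $\phi'/\phi=k\gamma'-\tau$, we have
$$a(F(|z|))=\frac k\tau\int_0^1x^{2k-1}e^{2\tau(F(|z|)-F(x|z|))}dx,$$
so $g$ is smooth. Also $X_1h=2F_z(\phi'/\phi)h$ and $\gamma'(F)F_z=1/(2z)$. Therefore
$$X_1g=F_z\Big(a'+2\frac{\phi'}\phi a\Big)h=\frac{kh}{2\tau z},$$
which is holomorphic.

Use $\int_0^y\phi^2$ to the left of the maximum of $|\phi|$, and $-\int_y^\infty\phi^2$ to its right. Log-concavity gives
$$\Big|\phi^{-2}\int_0^y\phi^2\Big|\lesssim\min\big(1,|\operatorname{Re}(\phi'/\phi)|^{-1}\big).$$
Thus $|a|\lesssim1$ and $|a'|\lesssim L$.

The maximum of $|\phi(F)|/|z|$ occurs where $\gamma'=T/(k-1)\lesssim L^2$, and there $|z|\gtrsim1/L$. Consequently, on $\Omega\cap B(0,R)$,
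$$|g|+|\bar\partial g|+|X_1g|\lesssim Le^{CLR}e^{-T\varrho},\tag{6.1}$$
with $C$ independent of $R$.

On the middle half of $J$ we have $|a|\gtrsim|J|\gtrsim1/L$, because $\int_{-1}^xe^{-i\pi x'}dx'\ne0$ for $|x|\le1/2$. The corresponding annulus in the $z$-plane has area $\gtrsim1/L$, since $F'(s)\lesssim s$.

**The contradiction.** Assume hypoellipticity at $0$. Let $\eta\in C_c^\infty(B(0,R))$ equal $1$ on $B(0,R/2)$, and form $U$ from $\eta g$ as in §5.1.

By (5.1), $G=\bar\partial\vartheta U=\pm\bar\partial X_1(\eta g)$ vanishes on $B(0,R/2)$. Also $NG=PU$. By (5.2) and (6.1),
$$\|G\|+T\|U-NG\|\lesssim Le^{CLR}T^{-1/2}.$$

Let $\chi\ge0$ be a cut-off equal to $1$ near $0$ and supported in $V'\cap B(0,R/2)$. Since $g=(i\tau)^{-1}\partial_tg$, integration by parts in $t$ and (5.3) give
$$\int\chi|g|^2=\int\chi\,(U-NG)_2\,\bar g+\int\chi\,(NG)_2\,\bar g\lesssim L^2e^{2CLR}T^{-2}.$$
The annulus above gives $\int\chi|g|^2\gtrsim L^{-3}e^{-2CLR}T^{-1}$. Hence
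$$\delta^{-1/4}\le T\lesssim L^5\delta^{-4CR},$$
which is false for small $R$. ∎

## 7. An example beyond the multiplier criteria

Write $z=x+iy$ and let $f_0=e^{-|x|^{-1/2}}(1+y^2)$. Near $0$, direct computation gives $D^2f_0\ge e^{-|x|^{-1/2}}I$.

For large $k$ let $z_k=2^{-k}+iy_k$, where $(y_k)$ is dense in a small interval about $0$. Let $\ell_k$ be the affine function tangent to $f_0$ at $z_k$, and put $\epsilon_k=2^{-20k}e^{-2^{k/2}}$. The set $\{f_0-\ell_k\le3\epsilon_k\}$ lies in a disc $D_k$ of radius $C2^{-10k}$ about $z_k$. On $D_k$ replace $f_0$ by
$$\ell_k+\epsilon_k\,m\big((f_0-\ell_k)/\epsilon_k,\,2\big).$$
The $C^j$ norm of this change is $O(\epsilon_k2^{C_jk})$. So the resulting function $f$ is smooth and convex, and it is affine near each $z_k$. Let $\Omega\subset\mathbb C^2$ equal $\{\operatorname{Im}w>f(z)\}$ near $0$.

**The earlier criteria fail.** Open Levi-flat pieces of $b\Omega$ accumulate at every point near $0$ of the complex tangential line $\{x=0,\ w=0\}$. A subelliptic or superlogarithmic multiplier vanishes on such a piece, since no compactness estimate holds there.

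Thus, if $\partial_b\eta$ is such a multiplier for a real smooth $\eta$, then $\eta$ is constant along a fixed segment of that line. So there is no system of cut-offs as required in [BPZ, BKPZ, Fa]. Each of (i), (ii) and (iii) fails as well.

**Nevertheless $\Box_1$ is hypoelliptic at $0$.** Suppose $0$ lies on a nondegenerate limit of flat segments. That limit is complex tangential, so near $0$ it lies in $\{x=0,\ w=0\}$.

We then obtain segments of a fixed length in an arbitrarily thin strip $\{|x|<\epsilon\}$ with the following property. On their $\rho$-neighborhoods, where $\rho\asymp1/L$ and $\delta\to0$, the function $f$ is within $O(\delta)$ of an affine function.

The discs $D_k$ near the strip have arbitrarily small total diameter, and only $O(\log(1/\rho))$ of them meet $\{|x|\ge\rho/8\}$. So each such neighborhood contains a disc of radius $\rho/8$ that lies in $\{|x|\ge\rho/8\}$ and misses every $D_k$. On that disc $f=f_0$, and the Hessian bound gives
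$$e^{-L}=\delta\gtrsim\rho^2e^{-C\sqrt L}.$$
This is impossible for large $L$. Hence Theorem B(1) applies.
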